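\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\cM{\mathcal{M}}
\def\cC{\mathcal{C}}
\def\cE{\mathcal{E}}
\def\al{\alpha}
\def\ep{\epsilon}
\def\vp{\varphi}
\def\La{\Lambda}

\begin{document}

\title[Eternal solutions of the Boltzmann equation]{Eternal solutions of the Boltzmann equation for Maxwellian molecules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper determines all solutions of the spatially homogeneous Boltzmann equation for Maxwellian molecules that are probability measures at every real time. No angular cutoff is imposed, and the energy may be infinite. We first attach to each admissible measure on $(0,1]$ an eternal solution, whose Fourier transform is trapped between two explicit functions of a solution of the linearized equation. Then we prove that, up to translations in velocity, there are no other eternal solutions. Finally, we deduce the conjecture that eternal solutions of finite energy are Maxwellians. The method comes from the theory of transition fronts of nonlocal Fisher-KPP equations.
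\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We consider the spatially homogeneous Boltzmann equation for Maxwellian molecules, posed for all real times:
\begin{equation}\label{main-eqn}
f_t=\int_{\R^d}\int_{S^{d-1}}b(\cos\theta)\big[f(v')f(v_*')-f(v)f(v_*)\big]\,d\sigma\,dv_*,\quad (t,v)\in\R\times\R^d.
\end{equation}
Here $d\geq2$, the velocities $v'$ and $v_*'$ are $\frac{v+v_*}{2}\pm\frac{|v-v_*|}{2}\sigma$, and $\theta$ is the angle between $\sigma$ and $v-v_*$. On the kernel we assume

\begin{itemize}
\item[\bf(H1)] {\it $b\geq0$ is measurable, $b(\cos\theta)=0$ for $\theta>\frac\pi2$, and
$$0<\beta_1:=\int_{S^{d-1}}b(\cos\theta)\sin^2\frac\theta2\,d\sigma<\infty.$$}
\end{itemize}

The restriction to $\theta\leq\frac\pi2$ is the usual symmetrization and costs no generality. Hypothesis (H1) covers all integrable (cutoff) kernels. It also covers true Maxwellian molecules, for which $d=3$ and $b(\cos\theta)\sin\theta$ behaves like $\theta^{-3/2}$ near $0$. The unknown $f(t)$ is the velocity distribution of a gas, and we normalize its mass to be $1$.

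Let $\beta$ be the image of the measure $b(\cos\theta)d\sigma$ under the map $s=\sin^2\frac\theta2$. It is an absolutely continuous measure on $(0,\frac12]$, and $\int s\,\beta(ds)=\beta_1$. For $\xi\in\R^d$ and a unit vector $\omega\perp\xi$, put
\begin{equation*}
\xi^-=s\xi+\sqrt{s(1-s)}\,|\xi|\omega,\quad \xi^+=\xi-\xi^-,
\end{equation*}
so that $|\xi^-|^2=s|\xi|^2$ and $|\xi^+|^2=(1-s)|\xi|^2$. We write $\vp^\pm=\vp(\xi^\pm)$, and $\langle\cdot\rangle$ for the average over $\omega$. By Bobylev's identity \cite{Bo88}, the weak form of \eqref{main-eqn}, tested against $e^{-i\xi\cdot v}$, is the following equation for $\vp(t,\xi)=\int e^{-i\xi\cdot v}f(t,dv)$:
\begin{equation}\label{fourier-eqn}
\vp_t=\int\langle\vp^+\vp^--\vp\rangle\,\beta(ds).
\end{equation}
The right-hand side makes sense (see Lemma \ref{lem-char}) under the condition

\begin{itemize}
\item[\bf(H2)] {\it the function $t\mapsto\iiint\min\{1,s|v-v_*|^2\}\,\beta(ds)f(t,dv)f(t,dv_*)$ is locally integrable.}
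\end{itemize}

This condition is automatic if the kernel is integrable, or if the energy $\int|v|^2f(t,dv)$ is locally bounded in $t$. By an \textit{eternal solution} of \eqref{main-eqn} we mean a weakly continuous family of probability measures $f(t)$, $t\in\R$, that satisfies (H2) and whose Fourier transform satisfies \eqref{fourier-eqn}, integrated in time, for every $\xi$. Maxwellians and Dirac masses are stationary examples.

A conjecture usually attributed to Villani (see the survey \cite{Vi02}) asserts that these are the only eternal solutions of finite energy. Cabannes \cite{Ca98} proved the corresponding statement for a semi-continuous model. For \eqref{main-eqn}, Bobylev and Cercignani \cite{BC02b} obtained it for solutions with finite moments of all orders. Finite energy alone gives no uniform rate of convergence to equilibrium \cite{CL03}, so the conjecture does not follow from the known relaxation estimates. When the energy is infinite, Bobylev and Cercignani \cite{BC02a,BC02b} found self-similar eternal solutions. Their existence and stability were studied further in \cite{BCG09,CK10,Mo12,MYZ17}, among others. We are not aware of a proof of the conjecture as stated, nor of any description of the set of all eternal solutions.

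We give both. To state the results, define
\begin{equation*}
\La(\al)=\int\big[(1-s)^\al+s^\al-1\big]\,\beta(ds)\in(-\infty,\infty],\quad\al\in\R.
\end{equation*}
Note that $\La(1)=0$ and $\La(\al)>0$ for $\al<1$. Let $\cM$ be the set of finite nonnegative Borel measures $\mu$ on $(0,1]$ such that $\int e^{t\La}d\mu<\infty$ for all $t>0$. For an integrable kernel, $\cM$ contains every finite nonnegative measure on $(0,1]$. For $\mu\in\cM$, put
\begin{equation*}
w_\mu(t,x)=\int x^\al e^{t\La(\al)}\mu(d\al),\quad (t,x)\in\R\times[0,\infty).
\end{equation*}

The first theorem gives a family of eternal solutions and the exact behavior of their Fourier transforms near the origin.

\begin{thm}\label{thm-exist}
Assume (H1). For each $\mu\in\cM$, there is exactly one eternal solution $f^\mu$ whose Fourier transform $\vp^\mu$ is real and satisfies
\begin{equation}\label{trap}
e^{-w_\mu(t,|\xi|^2)}\leq\vp^\mu(t,\xi)\leq\frac{1}{1+w_\mu(t,|\xi|^2)},\quad(t,\xi)\in\R\times\R^d.
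\end{equation}
Moreover,
\begin{itemize}
\item[\rm(i)] $f^0=\delta_0$, and for $\mu\neq0$ each $f^\mu(t)$ is a mixture of centered Maxwellians, and so has a positive radial density;
\item[\rm(ii)] for $\mu\ne0$, the quotient $\frac{1-\vp^\mu(t,\xi)}{w_\mu(t,|\xi|^2)}$ tends to $1$ as $w_\mu(t,|\xi|^2)\to0$, uniformly in $(t,\xi)$;
\item[\rm(iii)] different measures give different solutions.
\end{itemize}
\end{thm}

The measure $\mu=\frac\Theta2\delta_1$ gives the Maxwellian of temperature $\Theta$. If $\mu$ is a Dirac mass at some $\al<1$, then $f^\mu$ is self-similar by uniqueness, and we recover the solutions of Bobylev and Cercignani. Our main result is that the list is complete.

\begin{thm}\label{thm-class}
Assume (H1), and let $f$ be an eternal solution of \eqref{main-eqn}. Then there are a unique $m\in\R^d$ and a unique $\mu\in\cM$ such that
\begin{equation*}
f(t)=f^\mu(t,\cdot-m),\quad t\in\R.
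\end{equation*}
\end{thm}

No symmetry is assumed here, so isotropy about a fixed center is part of the conclusion. The conjecture follows, in a stronger form.

\begin{cor}\label{cor-conj}
Assume (H1), and let $f$ be an eternal solution. Suppose that, at one time $t_0$, $\int|v|^pf(t_0,dv)<\infty$ for every $p\in(0,2)$. Then $f$ is a stationary Maxwellian or a stationary Dirac mass. In particular, this holds for every eternal solution of finite energy.
\end{cor}

If $\La(\al)<\infty$ for some $\al<1$, as in the two cases mentioned after (H1), then the self-similar solutions show that no single $p<2$ suffices. The behavior of an arbitrary eternal solution as $t\to\pm\infty$ is described in Corollary \ref{cor-limits}. All our results concern Maxwellian kernels. Nothing is claimed for kernels that depend on $|v-v_*|$.

The method is taken from front propagation. If $\vp=1-u(t,|\xi|^2)$ is radial, then \eqref{fourier-eqn} reads
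\begin{equation}\label{kpp}
u_t(x)=\int\big[u((1-s)x)+u(sx)-u(x)-u((1-s)x)u(sx)\big]\,\beta(ds).
\end{equation}
In the variable $-\ln x$ this is a nonlocal equation of Fisher-KPP type, and $w_\mu$ solves its linearization at $0$. W. Shen and Z. Shen \cite{ShSh16}, building on an idea of Zlato\v{s} \cite{Zl12} (see also \cite{LiZl16}), constructed transition fronts of nonlocal Fisher-KPP equations between a solution $w$ of the linearized equation and a concave function $h(w)$ of it. This fixes the tail of a front uniformly in time, and they showed that the tail decides which solutions the front attracts. We follow that scheme, with
\begin{equation*}
h(y)=\frac{y}{1+y}.
\end{equation*}

For the classification we must run the scheme backwards and produce $w$ from an arbitrary solution. The obstacle is that $\vp$ is complex, so \eqref{fourier-eqn} has no comparison principle. The main observation is that $1-|\vp|^2$ is at once a sub-solution of the linearized equation and a super-solution of the Fisher-KPP equation (see \eqref{eqn-G}). This yields a linear solution that dominates it. Such linear solutions are identified by the following classical theorem.

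\begin{prop}[Choquet and Deny \cite{ChDe60,De60}]\label{prop-deny}
Let $\Sigma$ be a nonnegative Radon measure on $\R^n$ whose support lies in no proper closed subgroup. If $F\geq0$ is locally integrable and $F\ast\Sigma=F$, then $F(z)=\int e^{\zeta\cdot z}\mu(d\zeta)$ almost everywhere, for a nonnegative Borel measure $\mu$ carried by $\{\zeta:\int e^{-\zeta\cdot z}\Sigma(dz)=1\}$.
\end{prop}

Several other tools are borrowed. Bounding the difference of two solutions by the linearized equation is standard for Maxwellian molecules \cite{Bo88,ToVi99,CK10}. Estimates like those of Lemma \ref{lem-char} appear in \cite{CK10,Mo12}. The process $Y_\tau$ of Section \ref{sec-sub-super} is the tagged fragment of fragmentation theory \cite{Be06}. Theorems of Choquet-Deny type have long been used to classify fixed points of smoothing transforms \cite{DuLi83}.

Finally, Theorem \ref{thm-class} has analogues for other equations. Eternal solutions of Smoluchowski's equation with solvable kernels are represented by measures in \cite{Be02,MePe08}. Entire solutions of the local Fisher-KPP equation were built from measures by Hamel and Nadirashvili \cite{HaNa01}, whose density conjecture was recently proved by Guo, Wang and Zhou \cite{GWZ26}. We use none of these results.

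Section \ref{sec-sub-super} treats the linearized equation and provides the sub- and super-solutions. Section \ref{sec-construct} contains the proof of Theorem \ref{thm-exist}. Section \ref{sec-class} contains the proof of Theorem \ref{thm-class} and its consequences.

\section{Construction of sub- and super-solutions}\label{sec-sub-super}

Hypothesis (H1) is in force from now on. The letter $C$ denotes constants that may change from line to line.

\subsection{The linearized equation}

For a function $F$ on $(0,\infty)$, put
\begin{equation*}
LF(x)=\int\big[F((1-s)x)+F(sx)-F(x)\big]\beta(ds),\quad KF(x)=\int F(sx)\beta(ds).
\end{equation*}
For $\ep>0$, we write $L^\ep$ and $\La^\ep$ when $\beta$ is restricted to $s>\ep$, and $K_\ep$ when it is restricted to $s\leq\ep$. Let $\cC$ be the cone of nonnegative, nondecreasing, concave functions on $(0,\infty)$. Every $F\in\cC$ satisfies
\begin{equation}\label{concave}
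\min\{1,y\}F(x)\leq F(yx)\leq\max\{1,y\}F(x),\quad x,y>0.
\end{equation}
Consequently $F$ is subadditive, $y\mapsto F(xy)/y$ is nonincreasing, and
\begin{equation}\label{concave-2}
KF\geq\beta_1F,\quad 0\leq(L-L^\ep)F\leq K_\ep F.
\end{equation}
We fix the number $a=\beta_1/4$. Since $s\leq\frac12$,
\begin{equation}\label{Lambda}
\La(2)\leq-4a,\qquad\La(\al)\geq\int(s^\al-s)\beta(ds)\geq a(1-\al)\quad\text{for }\al\in(0,1].
\end{equation}

Take two independent Poisson point processes on $(0,\infty)\times(0,\frac12]$, with intensities $d\tau\,(1-s)\beta(ds)$ and $d\tau\,s\beta(ds)$. Let $Y_\tau$ be the product of the numbers $1-s$ over the points of the first process and of the numbers $s$ over the points of the second, up to time $\tau$. Let $Y^\ep_\tau$ be the same product over the points with $s>\ep$. As $\beta_1<\infty$, we have $Y^\ep_\tau\downarrow Y_\tau>0$ almost surely when $\ep\downarrow0$. Define
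\begin{equation*}
P_\tau F(x)=\E\big[F(xY_\tau)/Y_\tau\big],\quad P^\ep_\tau F(x)=\E\big[F(xY^\ep_\tau)/Y^\ep_\tau\big].
\end{equation*}
These are semigroups of positive operators. They commute with dilations, and hence with $K$ and $K_\ep$. For a function $F(t,x)$, the expression $P_\tau F(t-\tau)$ means $P_\tau$ applied to $F(t-\tau,\cdot)$.

The operator $L^\ep$ is bounded on the bounded functions on any interval $(0,x_1]$. Computing the generator of the compound Poisson process $\ln Y^\ep$ shows that $P^\ep_\tau=e^{\tau L^\ep}$. So Duhamel's principle holds. That is, if $F$ is bounded, $F_t\leq L^\ep F+S$, and $|S|$ is dominated on each $(0,x_1]$ by a locally integrable function of $t$, then
\begin{equation}\label{duhamel-ep}
F(t)\leq P^\ep_TF(t-T)+\int_0^TP^\ep_\tau S(t-\tau)\,d\tau .
\end{equation}

\begin{lem}\label{lem-P}
The following hold.
\begin{itemize}
\item[\rm(i)] $P_\tau x^\al=e^{\tau\La(\al)}x^\al$ and $P^\ep_\tau x^\al=e^{\tau\La^\ep(\al)}x^\al$ for $\al\in\R$ and $\tau>0$.
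\item[\rm(ii)] If $F\in\cC$, then $F\leq P^\ep_\tau F\uparrow P_\tau F$ as $\ep\downarrow0$, and $P_\tau F\in\cC$ when it is finite. Also $KF\leq CP_1F$, where $C$ depends only on $\beta_1$.
\end{itemize}
\end{lem}
\begin{proof}
Part (i) is the exponential formula for Poisson processes. The first claims of (ii) follow from the monotonicity of $F(xy)/y$ in $y$. With probability $1-e^{-\beta_1}$, the second process has a point before time $1$. The mark $s$ of its first point has law $s\beta(ds)/\beta_1$, and then $Y_1\leq s$. Hence $P_1F\geq(1-e^{-\beta_1})\beta_1^{-1}KF$.
\end{proof}

We call a function $R(t,x)$ \textit{negligible} if, for all $t\in\R$ and $x_1>0$, there is $C$ such that
\begin{equation*}
P_\tau|R|(t-\tau)\leq Ce^{-a\tau}\quad\text{on }(0,x_1],\quad\tau\geq0.
\end{equation*}

\begin{lem}\label{lem-W}
Let $W=w_\nu$ with $\nu\in\cM$.
\begin{itemize}
\item[\rm(i)] $W$ is continuous and nondecreasing in $t$, with $W(t,\cdot)\in\cC$, $W(t,0)=0$ and $P_\tau W(t-\tau)=W(t)$. We have $KW=w_{\nu'}$ for some $\nu'\in\cM$, and
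\begin{equation}\label{diag}
W(t-\tau,xe^{-a\tau})\leq e^{-a\tau}W(t,x),\quad\tau\geq0.
\end{equation}
\item[\rm(ii)] The products $W\cdot KW$ and $W^2$ are negligible. If $R$ is continuous and $|R|\leq W\cdot KW$, then $\cE(t)=\int_0^\infty P_\tau R(t-\tau)d\tau$ is continuous and negligible.
\item[\rm(iii)] Let $F$ and $S$ be continuous real functions, with $F$ bounded. Suppose that on each quadrant $\{t\leq t_1,\ x\leq x_1\}$ there is $C$ such that, for all small $\ep$,
\begin{equation*}
|F|+|S|\leq CKW,\quad F_t\leq L^\ep F+S+CK_\ep W.
\end{equation*}
Then $F(t)\leq P_TF(t-T)+\int_0^TP_\tau S(t-\tau)d\tau$ for all $t\in\R$ and $T>0$.
\end{itemize}
\end{lem}
\begin{proof}
(i) The measure $\nu'$ has density $\int s^\al\beta(ds)\leq\La(\al)+\beta_1$ with respect to $\nu$, so $\nu'\in\cM$. The rest follows from Lemma \ref{lem-P}(i) and \eqref{Lambda}.

(ii) Fix $t$, and apply \eqref{diag} to $W$ and $KW$. If $y\leq e^{-a\tau}$, we get $KW(t-\tau,y)\leq e^{-a\tau}KW(t,1)$. If $y\geq e^{-a\tau}$, then \eqref{concave} gives $W(t-\tau,y)\leq yW(t,1)$, and likewise for $KW$. Thus
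\begin{equation*}
(W\cdot KW)(t-\tau,y)\leq C\big(e^{-a\tau}W(t-\tau,y)+y^2\big).
\end{equation*}
Applying $P_\tau$ gives the bound $C(e^{-a\tau}W(t,x)+e^{-4a\tau}x^2)$. So $W\cdot KW$ is negligible, and so is $W^2$, by \eqref{concave-2}. Since $W\cdot KW$ is nondecreasing in both variables, $\cE$ is continuous by dominated convergence. Finally, $P_T|\cE|(t-T)\leq\int_T^\infty P_\tau|R|(t-\tau)d\tau\leq Ce^{-aT}$.

(iii) We let $\ep\to0$ in \eqref{duhamel-ep}. First, $P^\ep_\tau K_\ep W(t-\tau)\leq K_\ep W(t)\to0$. Next,
\begin{equation*}
|S(t-\tau,xY^\ep_\tau)|/Y^\ep_\tau\leq C\,KW(t-\tau,xY_\tau)/Y_\tau,
\end{equation*}
and the right-hand side has expectation $CKW(t,x)$. The same bound holds for $F$. Dominated convergence completes the proof.
\end{proof}

\begin{lem}\label{lem-rep}
Let $F:\R\times(0,\infty)\to[0,\infty)$ be continuous, or nondecreasing in both variables. Suppose that $P_\tau F(t-\tau)=F(t)$ for all $t\in\R$ and $\tau>0$, that $F(0,x)\to0$ as $x\to0$, and that $F(0,x)=O(x)$ as $x\to\infty$. Then $F=w_\mu$ for some $\mu\in\cM$.
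\end{lem}
\begin{proof}
In the variables $(t,\ln x)\in\R^2$, we have $F=F\ast\Sigma$, where $\Sigma$ is the Radon measure
\begin{equation*}
\Sigma=\int_0^1\E\big[Y_\tau^{-1}\delta_{(\tau,-\ln Y_\tau)}\big]d\tau.
\end{equation*}
On the event that the second Poisson process has a point before time $\tau$, the variable $\ln Y_\tau$ has a density. Hence $\Sigma$ has a nonzero absolutely continuous part, and no proper closed subgroup contains its support.

The function $e^{\lambda t}x^\al$ is invariant under convolution with $\Sigma$ exactly when $\int_0^1e^{\tau(\La(\al)-\lambda)}d\tau=1$, that is, when $\lambda=\La(\al)<\infty$. By Proposition \ref{prop-deny}, $F=\int x^\al e^{t\La(\al)}\mu(d\al)$ almost everywhere, for a measure $\mu$ on $\{\La<\infty\}\subset\R$. The right-hand side is convex in $(t,\ln x)$, so it is finite and continuous everywhere. Under either assumption on $F$, equality then holds everywhere. The behavior of $F(0,\cdot)$ at $0$ and at $\infty$ forces $\mu$ to be carried by $(0,1]$.
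\end{proof}

\subsection{The sub- and super-solutions}

For $\psi=\psi(t,x)$, the radial form of \eqref{fourier-eqn} with cutoff $\ep$ is
\begin{equation}\label{radial-ep}
\psi_t=\int_{s>\ep}(\psi^+\psi^--\psi)\,\beta(ds),
\end{equation}
where now $\psi^+=\psi(t,(1-s)x)$ and $\psi^-=\psi(t,sx)$.

\begin{prop}\label{prop-sub-super}
Suppose that $w_t=L^\ep w$ and $w(t,\cdot)\in\cC$ for all $t$. Then $e^{-w}$ is a sub-solution and $1-h(w)=(1+w)^{-1}$ is a super-solution of \eqref{radial-ep}.
\end{prop}
\begin{proof}
Put $\delta=w^++w^--w$ and $p=w^+w^-$, so that $w_t=\int_{s>\ep}\delta\,\beta(ds)$. Since $w\in\cC$, we have $0\leq\delta\leq\min\{w^+,w^-\}\leq w$.

The first claim follows from $-\delta e^{-w}\leq e^{-w}(e^{-\delta}-1)$. For the second, note that $(1+w^+)(1+w^-)=1+w+\delta+p$. It is therefore enough to have
\begin{equation*}
-\frac{\delta}{(1+w)^2}\geq\frac{1}{1+w+\delta+p}-\frac1{1+w}.
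\end{equation*}
This is equivalent to $p(1+w)\geq\delta^2+\delta p$, which holds because $\delta^2\leq p$ and $\delta\leq w$.
\end{proof}

\subsection{Some estimates for characteristic functions}

Given a probability measure $f$ with Fourier transform $\vp$, we set
\begin{equation*}
G(\xi)=1-|\vp(\xi)|^2,\quad g(x)=\iint h(x|v-v_*|^2)f(dv)f(dv_*).
\end{equation*}
Both are unchanged when $f$ is translated. Clearly $g\in\cC$, $g\leq1$ and $g(0+)=0$. Condition (H2) says that $Kg(t,1)$ is locally integrable in $t$.

Let $Z$ be a random vector with $\E e^{iZ\cdot z}=(1+|z|^2)^{-1}$. It is a standard Gaussian vector times the square root of an independent exponential variable of mean $2$. So its law is rotation invariant and has all moments.

\begin{lem}\label{lem-char}
For all $\xi$, $s$, $\omega$ and $x$,
\begin{itemize}
\item[\rm(i)] $g(x)=\E\,G(\sqrt xZ)$ and $G(\xi)\leq4g(|\xi|^2)$;
\item[\rm(ii)] $|\vp^+\vp^--\vp|^2\leq G^+G^-$;
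\item[\rm(iii)] $|\langle\vp^+\vp^--\vp\rangle|\leq3g(s|\xi|^2)$.
\end{itemize}
In particular, if $|1-\vp(\xi)|\leq F(|\xi|^2)$ for some $F\in\cC$, then $g\leq CF$, with $C$ depending only on $d$.
\end{lem}
\begin{proof}
Write $z=v-v_*$. Part (i) follows from $G(\xi)=\iint(1-\cos\xi\cdot z)f(dv)f(dv_*)$ and $1-\cos y\leq4h(y^2)$. Part (ii) is the Cauchy-Schwarz inequality for the covariance of $e^{-i\xi^+\cdot v}$ and $e^{i\xi^-\cdot v}$ under $f$.

For (iii), symmetrizing in $v$ and $v_*$ gives
\begin{equation*}
\langle\vp^+\vp^--\vp\rangle=\frac12\iint\Big[e^{-i\xi\cdot v}\langle e^{i\xi^-\cdot z}-1\rangle+e^{-i\xi\cdot v_*}\langle e^{-i\xi^-\cdot z}-1\rangle\Big]f(dv)f(dv_*).
\end{equation*}
Put $y=s|\xi|^2|z|^2$. As $\langle\xi^-\rangle=s\xi$, we have $|\langle e^{\pm i\xi^-\cdot z}-1\rangle\mp is\xi\cdot z|\leq y/2$. Also $s|\xi\cdot z||e^{-i\xi\cdot v}-e^{-i\xi\cdot v_*}|\leq y$. So half of the bracket is at most $\min\{2,y\}\leq3h(y)$ in modulus.

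The last claim follows from (i), the bound $G\leq2|1-\vp|$ and \eqref{concave}.
\end{proof}

\section{Construction of eternal solutions}\label{sec-construct}

This section proves Theorem \ref{thm-exist}. We first obtain $f^\mu$ as a limit of solutions started at time $-n$.

\begin{prop}\label{prop-exist}
For each $\mu\in\cM$, there is an eternal solution whose Fourier transform satisfies \eqref{trap} and is a completely monotone function of $|\xi|^2$.
\end{prop}
\begin{proof}
Write $w=w_\mu$ and $t_+=\max\{t,0\}$. Let $\ep=1/n$ and $\ell=\beta((\ep,\frac12])$, and put
\begin{equation*}
w^n(t,x)=\int x^\al e^{t\La^\ep(\al)}\mu(d\al).
\end{equation*}
Then $w^n_t=L^\ep w^n$, $w^n(t,\cdot)\leq w(t_+,\cdot)$, and $w^n\to w$ pointwise. For $t\geq-n$, let $\psi^n$ solve \eqref{radial-ep} in the form
\begin{equation*}
\psi^n(t)=e^{-\ell(t+n)}e^{-w^n(-n)}+\int_{-n}^te^{-\ell(t-\tau)}\int_{s>\ep}(\psi^n)^+(\psi^n)^-(\tau)\,\beta(ds)\,d\tau.
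\end{equation*}
The datum $e^{-w^n(-n,x)}$ is completely monotone in $x$ and equals $1$ at $x=0$. Each Picard iterate inherits these two properties, and so does $\psi^n$. By Bernstein's theorem, $\vp^n(t,\xi)=\psi^n(t,|\xi|^2)$ is a characteristic function.

The product $\psi^+\psi^-$ is order preserving and Lipschitz on functions with values in $[0,1]$. So Gronwall's lemma gives the comparison principle for \eqref{radial-ep} in that class, and Proposition \ref{prop-sub-super} yields
\begin{equation*}
e^{-w^n}\leq\psi^n\leq(1+w^n)^{-1},\quad t\geq-n.
\end{equation*}
In particular $0\leq1-\vp^n(t,\xi)\leq w(t_+,|\xi|^2)$. It follows that
\begin{equation*}
|\vp^n(t,\xi)-\vp^n(t,\xi')|^2\leq2\big(1-\vp^n(t,\xi-\xi')\big)\leq2w(t_+,|\xi-\xi'|^2).
\end{equation*}
By Lemma \ref{lem-char}, the integrand in \eqref{radial-ep} is bounded by $Cw(t_+,s|\xi|^2)$. This bound is $\beta$-integrable, and it gives $|\vp^n_t|\leq CKw(t_+,|\xi|^2)$.

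Hence a subsequence of $\vp^n$ converges locally uniformly. The limit satisfies \eqref{trap} and is completely monotone in $|\xi|^2$. It is the Fourier transform of a weakly continuous family of probability measures. It solves \eqref{fourier-eqn} by dominated convergence, and (H2) holds because $g\leq Cw$.
\end{proof}

Next we show that an eternal solution is determined by the tail of its spherical mean. For a function $F(t,\xi)$, let $F^\circ(t,x)$ denote its mean over the sphere $|\xi|^2=x$.

\begin{prop}\label{prop-unique}
Let $\vp_1$ and $\vp_2$ be the Fourier transforms of two eternal solutions, and let $W=w_\nu$ with $\nu\in\cM$. Suppose that $|1-\vp_j(t,\xi)|\leq W(t,|\xi|^2)$ for $j=1,2$, and that $\vp_1^\circ-\vp_2^\circ$ is negligible. Then $\vp_1=\vp_2$.
\end{prop}
\begin{proof}
Let $\|\cdot\|$ be the norm of $L^2(S^{d-1})$ for the uniform probability measure. Fix an interval $I=[s_0,\frac12]$ with $s_0>0$ and $\beta(I)>0$.

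\medskip
\noindent\textbf{Step 1.} We record a gain coming from angular averaging. For $\chi\in L^2(S^{d-1})$ and $e\in S^{d-1}$, put $T_s\chi(e)=\langle\chi(\sqrt{1-s}\,e-\sqrt s\,\omega)\rangle$, the average being over unit vectors $\omega\perp e$. On spherical harmonics of degree $n$, $T_s$ is multiplication by $p_n(\sqrt{1-s})$. Here $p_n$ is the Gegenbauer polynomial normalized by $p_n(1)=1$, which is the Chebyshev polynomial when $d=2$. Recall that $|p_n|\leq1$ on $[-1,1]$.

Since $\beta$ is absolutely continuous, $\int_Ip_n(\sqrt{1-s})^2\beta(ds)<\beta(I)$ for each $n\geq1$. As $n\to\infty$, these integrals tend to $0$ if $d\geq3$. They tend to $\beta(I)/2$ if $d=2$, by the Riemann-Lebesgue lemma. So there is $\delta>0$ such that
\begin{equation*}
\int_I\big(\|\chi\|^2-\|T_s\chi\|^2\big)\beta(ds)\geq2\delta\big(\|\chi\|^2-|\chi^\circ|^2\big),
\end{equation*}
where $\chi^\circ$ is the mean of $\chi$. Dividing by $2\|\chi\|$ when $\chi\neq0$, we obtain
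\begin{equation}\label{gain}
\int_I\big(\|\chi\|-\|T_s\chi\|\big)\beta(ds)\geq\delta\big(\|\chi\|-|\chi^\circ|\big).
\end{equation}

\medskip
\noindent\textbf{Step 2.} Let $D=\vp_1-\vp_2$, and define
\begin{equation*}
A(t,x)=\|D(t,\sqrt x\,\cdot)\|,\quad\Gamma_s(t,x)=A(t,x)-\|T_sD(t,\sqrt x\,\cdot)\|.
\end{equation*}
Then $0\leq\Gamma_s\leq A\leq2W$. Let $\ep<s_0$. By Lemma \ref{lem-char},
\begin{equation*}
D_t=\int_{s>\ep}\big\langle D^+\vp_1^-+\vp_2^+D^--D\big\rangle\beta(ds)+O(K_\ep W).
\end{equation*}
We take norms on the sphere $|\xi|^2=x$. If $\xi$ and then $\omega$ are chosen uniformly, each of $\xi^\pm$ is uniform on its own sphere. As $|\vp_j|\leq1$, Jensen's inequality gives
\begin{equation*}
\|\langle D^+\vp_1^-\rangle\|\leq A(t,(1-s)x),\quad\|\langle\vp_2^+D^-\rangle\|\leq A(t,sx).
\end{equation*}
Hence $A_t\leq L^\ep A+CK_\ep W$, and Lemma \ref{lem-W}(iii) yields
\begin{equation}\label{A-sub}
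A(t)\leq P_\tau A(t-\tau),\quad\tau\geq0.
\end{equation}

For $s\in I$, we may use $|1-\vp_1^-|\leq W(t,x)$ instead, and get
\begin{equation*}
\|\langle D^+\vp_1^-\rangle\|\leq(A-\Gamma_s)(t,(1-s)x)+2W(t,x)^2.
\end{equation*}
Therefore
\begin{equation*}
A_t\leq L^\ep A-\int_I\Gamma_s(t,(1-s)x)\beta(ds)+CW^2+CK_\ep W.
\end{equation*}
We apply Lemma \ref{lem-W}(iii) again. Since $A\geq0$, $P_TA(t-T)\leq2W(t)$ and $W^2$ is negligible, we find that for all $t$ and $x_1$ there is $C$ such that
\begin{equation*}
\int_0^\infty\int_I\big[P_\tau\Gamma_s(t-\tau)\big]((1-s)x)\,\beta(ds)\,d\tau\leq C,\quad x\leq4x_1.
\end{equation*}

Integrate this against $dx/x$ over $[x_1,4x_1]$. For each $s$, the point $(1-s)x$ then covers $[x_1,2x_1]$. Using \eqref{gain} and the negligibility of $D^\circ$, we arrive at
\begin{equation*}
\int_0^\infty\int_{x_1}^{2x_1}P_\tau A(t-\tau)\,\frac{dx}x\,d\tau<\infty.
\end{equation*}
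By \eqref{A-sub}, the inner integral is at least $\int_{x_1}^{2x_1}A(t,x)\frac{dx}{x}$ for every $\tau$. So this last quantity vanishes. As $t$ and $x_1$ are arbitrary and $D$ is continuous, $D\equiv0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-exist}]
Existence is Proposition \ref{prop-exist}. The bounds \eqref{trap} imply
\begin{equation}\label{trap-2}
w_\mu-w_\mu^2\leq h(w_\mu)\leq1-\vp^\mu\leq w_\mu,
\end{equation}
and $w_\mu^2$ is negligible. So uniqueness follows from Proposition \ref{prop-unique}.

(i) By Bernstein's theorem, $\vp^\mu(t,\xi)=\int_{[0,\infty)}e^{-\vartheta|\xi|^2}\rho_t(d\vartheta)$ for a probability measure $\rho_t$. If $\mu\neq0$, then \eqref{trap} shows that $\vp^\mu(t,\xi)\to0$ as $|\xi|\to\infty$, so $\rho_t(\{0\})=0$. If $\mu=0$, then $\vp^\mu\equiv1$.

(ii) This is immediate from \eqref{trap-2}.

(iii) By \eqref{trap-2}, $w_\mu(0,\cdot)=\lim_{T\to\infty}P_T(1-\vp^\mu)^\circ(-T)$. The function $w_\mu(0,\cdot)$ determines $\mu$, by uniqueness for the Laplace transform.
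\end{proof}

\section{Classification of eternal solutions}\label{sec-class}

Let $f$ be an arbitrary eternal solution, and let $\vp(t,\xi)$, $G(t,\xi)$ and $g(t,x)$ be the functions associated with $f(t)$. The classification rests on the following a priori bound, which we prove in Subsection \ref{subsec-major}.

\begin{lem}\label{lem-major}
There is $\nu\in\cM$ such that $g\leq w_\nu$ on $\R\times(0,\infty)$.
\end{lem}

\subsection{The center of an eternal solution}

Lemma \ref{lem-major} controls only the modulus of $\vp$. We now control its phase. The solution need not have a mean, so the center is found as a limit of truncated means.

\begin{prop}\label{prop-center}
There are $m\in\R^d$ and $\tilde\nu\in\cM$ such that $|1-e^{im\cdot\xi}\vp(t,\xi)|\leq w_{\tilde\nu}(t,|\xi|^2)$ for all $(t,\xi)$.
\end{prop}
\begin{proof}
Let $U=w_\nu+Kw_\nu$, with $\nu$ from Lemma \ref{lem-major}. By Lemma \ref{lem-W}(i), $U$ is again given by a measure in $\cM$. We have $g\leq U$, and $|\vp_t(t,\xi)|\leq3U(t,|\xi|^2)$ by Lemma \ref{lem-char}(iii).

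Given $t\in\R$ and $r>0$, choose $v_0$ with $\int h(r^2|v-v_0|^2)f(t,dv)\leq g(t,r^2)$, and put
\begin{equation*}
p=\int_{|v-v_0|\leq1/r}(v-v_0)f(t,dv),\quad c=c(t,r)=v_0+p.
\end{equation*}
For $|\xi|\leq r$, Taylor's formula gives $|e^{i\xi\cdot v_0}\vp(t,\xi)-1+i\xi\cdot p|\leq4g(t,r^2)$. Jensen's inequality gives $r^2|p|^2\leq2g(t,r^2)$. Hence
\begin{equation}\label{local-center}
|\vp(t,\xi)-e^{-ic\cdot\xi}|\leq5U(t,r^2),\quad|\xi|\leq r.
\end{equation}
We will also use an elementary fact: if $|e^{-ic\cdot\xi}-e^{-ic'\cdot\xi}|\leq\rho\leq1$ for all $|\xi|\leq r$, then $r|c-c'|\leq2\rho$.

Suppose now that $\rho:=U(t,r^2)\leq\frac1{13}$. Such pairs $(t,r)$ exist, since $U(t,0)=0$. Let
\begin{equation*}
t_n=t-n,\quad r_n=re^{-an/2},\quad c_n=c(t_n,r_n).
\end{equation*}
By \eqref{diag}, $U(t_n,r_n^2)\leq e^{-an}\rho$. So \eqref{local-center} and the bound on $\vp_t$ give
\begin{equation*}
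|e^{-ic_n\cdot\xi}-e^{-ic_{n+1}\cdot\xi}|\leq13e^{-an}\rho,\quad|\xi|\leq r_{n+1}.
\end{equation*}
Thus $r|c_n-c_{n+1}|\leq Ce^{-an/2}\rho$. It follows that $c_n$ converges to some $m$ with $r|c_0-m|\leq C\rho$, and therefore
\begin{equation}\label{global-center}
|\vp(t,\xi)-e^{-im\cdot\xi}|\leq CU(t,r^2),\quad|\xi|\leq r,
\end{equation}
where $C$ depends only on $a$.

The limit $m$ does not depend on $(t,r)$. Indeed, let $t_n'$, $r_n'$, $c_n'$ come from a second pair. Since $t_n-t_n'$ and $r_n/r_n'$ are constant, the same estimates give $|e^{-ic_n\cdot\xi}-e^{-ic'_n\cdot\xi}|=O(e^{-an})$ for $|\xi|\leq\min\{r_n,r_n'\}$. So $|c_n-c_n'|=O(e^{-an/2})$.

Finally, if $U(t,r^2)>\frac1{13}$, then \eqref{global-center} holds trivially with $C=26$. Taking $r=|\xi|$ proves the proposition.
\end{proof}

\subsection{Proof of Theorem \ref{thm-class}}

Since $\xi^++\xi^-=\xi$, the function $e^{im\cdot\xi}\vp$ also solves \eqref{fourier-eqn}. After translating $f$, we may thus assume that $u=1-\vp$ satisfies
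\begin{equation*}
|u(t,\xi)|\leq W(t,|\xi|^2),\quad W=w_{\tilde\nu}.
\end{equation*}
Then $g\leq CW$ by Lemma \ref{lem-char}.

As $u(t,-\xi)=\overline{u(t,\xi)}$, the spherical mean $u^\circ$ is real and nonnegative. For the same reason
\begin{equation*}
R=\int\langle u^+u^-\rangle^\circ\,\beta(ds)
\end{equation*}
is real. It is continuous and satisfies $|R|\leq W\cdot KW$. We average \eqref{fourier-eqn} over spheres. For $s>\ep$ we use $\vp-\vp^+\vp^-=u^++u^--u-u^+u^-$. For $s\leq\ep$ we use Lemma \ref{lem-char}(iii) and $|u^+|\leq2$. The result is
\begin{equation*}
\big|u^\circ_t-L^\ep u^\circ+R\big|\leq CK_\ep W.
\end{equation*}
Lemma \ref{lem-W}(iii), applied to $u^\circ$ and to $-u^\circ$, gives
\begin{equation*}
P_Tu^\circ(t-T)=u^\circ(t)+\int_0^TP_\tau R(t-\tau)\,d\tau.
\end{equation*}

By Lemma \ref{lem-W}(ii), the limit $w(t)=\lim_{T\to\infty}P_Tu^\circ(t-T)$ exists and is continuous, and $w-u^\circ$ is negligible. Moreover $0\leq w\leq W$, and $P_\tau w(t-\tau)=w(t)$ by dominated convergence. Lemma \ref{lem-rep} now shows that $w=w_\mu$ for some $\mu\in\cM$.

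By \eqref{trap-2}, we have $|1-\vp^\mu|\leq W$, and $(1-\vp^\mu)^\circ-w$ is negligible. So $\vp^\circ-(\vp^\mu)^\circ$ is negligible, and Proposition \ref{prop-unique} gives $\vp=\vp^\mu$.

A probability measure has at most one center of symmetry, so $m$ is unique. Then $\mu$ is unique by Theorem \ref{thm-exist}(iii). \qed

\subsection{Proof of Lemma \ref{lem-major}}\label{subsec-major}

The proof has four steps.

\medskip
\noindent\textbf{Step 1.} We derive two differential inequalities for $g$. For complex numbers $p$ and $q$, one has $2\,{\rm Re}\,\bar p(q-p)=|q|^2-|p|^2-|q-p|^2$. With $p=\vp$ and $q=\vp^+\vp^-$, equation \eqref{fourier-eqn} gives
\begin{equation}\label{eqn-G}
G_t=\int\big\langle G^++G^--G-H\big\rangle\beta(ds),\quad H=G^+G^--|\vp^+\vp^--\vp|^2.
\end{equation}
By Lemma \ref{lem-char}(ii), $0\leq H\leq G^+G^-$.

Put $\xi=\sqrt xZ$ in \eqref{eqn-G} and take expectations. The integrand is at most $6(1+|Z|^2)g(t,sx)$ in modulus, by Lemma \ref{lem-char}(iii) and \eqref{concave}, so Fubini's theorem applies. For fixed $s$ and uniform $\omega$, the vectors $\xi^+$ and $\xi^-$ have the laws of $\sqrt{(1-s)x}\,Z$ and $\sqrt{sx}\,Z$. Also
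\begin{equation*}
G^+G^-\leq16(1+|Z|^2)^2g(t,x)g(t,sx)
\end{equation*}
by Lemma \ref{lem-char}(i). With $C_0=16\,\E(1+|Z|^2)^2$, we conclude that
\begin{equation}\label{eqn-g}
Lg-C_0\,g\,Kg\leq g_t\leq Lg.
\end{equation}

\medskip
\noindent\textbf{Step 2.} We show that the nonlinear term is small in the past. We first claim that
\begin{equation}\label{h-ineq}
Lh(y)+ayh'(y)\geq\tfrac1{16}Kh(y),\quad y>0.
\end{equation}
Both terms on the left are nonnegative. Let $y\geq1$. Since $h(p)+h(q)-h(p+q)\geq h(p)h(q)$ for $p,q\geq0$, and $h((1-s)y)\geq\frac13$, we have $Lh(y)\geq\frac13Kh(y)$. If $y\leq1$, then $ayh'(y)\geq\frac{ay}4=\frac{\beta_1y}{16}\geq\frac1{16}Kh(y)$. This proves \eqref{h-ineq}.

Take $y=x|v-v_*|^2$ in \eqref{h-ineq} and integrate against $f(t,dv)f(t,dv_*)$. Together with \eqref{eqn-g}, this gives
\begin{equation}\label{transport}
g_t+axg_x\geq\big(\tfrac1{16}-C_0g\big)Kg.
\end{equation}

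Fix $t_0\in\R$, and choose $x_0>0$ with $g(t_0,x_0)<\frac1{32C_0}$. For $\tau\geq0$, put
\begin{equation*}
y_\tau=x_0e^{-a\tau},\quad\gamma(\tau)=g(t_0-\tau,y_\tau),\quad\eta(\tau)=Kg(t_0-\tau,y_\tau).
\end{equation*}
The function $g_x$ is continuous. The function $g_t$ is continuous in $x$ for almost every $t$, and is locally dominated by a multiple of $Kg(t,1)$. So $\gamma$ is locally absolutely continuous, and the chain rule and \eqref{transport} give
\begin{equation*}
\gamma'\leq-\big(\tfrac1{16}-C_0\gamma\big)\eta.
\end{equation*}
Hence $\gamma$ stays below $\frac1{32C_0}$, we have $\gamma'\leq-\eta/32$, and
\begin{equation}\label{eta}
C_0\int_0^\infty\eta(\tau)\,d\tau\leq1.
\end{equation}
By \eqref{concave}, $Kg(t_0-\tau,y)\leq\eta(\tau)\max\{1,y/y_\tau\}$. Since $g\leq1$, it follows that
\begin{equation}\label{nonlinear}
(g\,Kg)(t_0-\tau,y)\leq\eta(\tau)\big[g(t_0-\tau,y)+e^{2a\tau}x_0^{-2}y^2\big],\quad y>0.
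\end{equation}

\medskip
\noindent\textbf{Step 3.} We bound the linear evolution of $g$ from the remote past. By \eqref{Lambda}, $\La^\ep(2)\leq-2a$ for small $\ep$. For such $\ep$, fix $x>0$ and put
\begin{equation*}
M(T)=\big[P^\ep_Tg(t_0-T)\big](x)+x_0^{-2}x^2.
\end{equation*}
This is a locally bounded function of $T\geq0$. By \eqref{eqn-g} and \eqref{concave-2}, $g_t\geq L^\ep g-C_0gKg$. We apply \eqref{duhamel-ep} to $-g$, and use \eqref{nonlinear} and Lemma \ref{lem-P}(i), to get
\begin{equation*}
M(T)\leq M(0)+C_0\int_0^T\eta(\tau)M(\tau)\,d\tau.
\end{equation*}
Gronwall's lemma and \eqref{eta} give $M(T)\leq3M(0)$. Letting $\ep\downarrow0$ with the help of Lemma \ref{lem-P}(ii), we obtain
\begin{equation}\label{moderate}
\sup_{T\geq0}\big[P_Tg(t_0-T)\big](x)\leq3\big(g(t_0,x)+x_0^{-2}x^2\big).
\end{equation}
Here $t_0\in\R$ is arbitrary, and $x_0$ depends on $t_0$.

\medskip
\noindent\textbf{Step 4.} We construct the majorant. By \eqref{eqn-g} and \eqref{concave-2}, $g_t\leq L^\ep g+K_\ep g$. So \eqref{duhamel-ep} and Lemma \ref{lem-P}(ii) give
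\begin{equation*}
g(t)\leq P_Tg(t-T)+\int_0^TK_\ep P_\tau g(t-\tau)\,d\tau.
\end{equation*}
Lemma \ref{lem-P}(ii) also gives $KP_\tau g(t-\tau)\leq CP_{\tau+1}g(t-\tau)$. This is bounded in $\tau$, by \eqref{moderate} with $t_0=t+1$. By dominated convergence, the last integral tends to $0$ with $\ep$. Hence $g(t)\leq P_Tg(t-T)$ for all $t$ and $T$.

It follows that $P_Tg(t-T)$ is nondecreasing in $T$. Let $W(t)\geq g(t)$ be its limit as $T\to\infty$. By \eqref{moderate}, $W$ is finite and $W(t,0+)=0$. Also $W(t,\cdot)\in\cC$, so $W(0,x)=O(x)$ as $x\to\infty$. Monotone convergence gives $W(t)=P_\tau W(t-\tau)$, and then Lemma \ref{lem-P}(ii) shows that $W$ is nondecreasing in $t$. By Lemma \ref{lem-rep}, $W=w_\nu$ for some $\nu\in\cM$. \qed

\subsection{Consequences}

We begin with the conjecture.

\begin{proof}[Proof of Corollary \ref{cor-conj}]
By Theorem \ref{thm-class}, we may assume that $f=f^\mu$. For $p\in(0,2)$, the bound \eqref{trap-2} and the moment assumption give
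\begin{equation*}
h(w_\mu(t_0,|\xi|^2))\leq\int(1-\cos\xi\cdot v)f(t_0,dv)\leq C|\xi|^p.
\end{equation*}
So $w_\mu(t_0,x)=O(x^{p/2})$ as $x\to0$, which forces $\mu((0,\frac p2))=0$. As $p<2$ is arbitrary, $\mu=c\,\delta_1$ for some $c\geq0$, and $w_\mu=cx$. The stationary solution $e^{-c|\xi|^2}$ of \eqref{fourier-eqn} satisfies \eqref{trap}. By Theorem \ref{thm-exist}, it equals $\vp^\mu$.
\end{proof}

Finally, every eternal solution issues from an equilibrium, and every nonstationary one sends all its mass to infinite velocities.

\begin{cor}\label{cor-limits}
Assume (H1), and let $f=f^\mu(\cdot,\cdot-m)$ be an eternal solution. As $t\to-\infty$, $f(t)$ converges weakly to the Maxwellian with mean $m$ and temperature $2\mu(\{1\})$, which is understood to be $\delta_m$ if $\mu(\{1\})=0$. If $\mu((0,1))>0$, then $f(t,B)\to0$ as $t\to\infty$ for every ball $B$.
\end{cor}
\begin{proof}
We may take $m=0$. Let $t_n\to-\infty$. For large $n$, the functions $\vp^\mu(t+t_n,\xi)$ satisfy $0\leq1-\vp^\mu(t+t_n,\xi)\leq w_\mu(t,|\xi|^2)$. As in the proof of Proposition \ref{prop-exist}, a subsequence converges locally uniformly to the Fourier transform of an eternal solution. Since $w_\mu(t+t_n,x)\to\mu(\{1\})x$, the limit satisfies \eqref{trap} for the measure $\mu(\{1\})\delta_1$. By Theorem \ref{thm-exist}, it equals $e^{-\mu(\{1\})|\xi|^2}$. This proves the first claim.

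If $\mu((0,1))>0$, then $w_\mu(t,x)\to\infty$ as $t\to\infty$ for each $x>0$. By \eqref{trap}, $\vp^\mu(t,\xi)\to0$ for $\xi\neq0$. Integrating against a Gaussian in $\xi$ gives $\int e^{-|v|^2}f(t,dv)\to0$, which is the second claim.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Be02} J. Bertoin, Eternal solutions to Smoluchowski's coagulation equation with additive kernel and their probabilistic interpretations, Ann. Appl. Probab. 12 (2002), 547--564.

\bibitem{Be06} J. Bertoin, Random Fragmentation and Coagulation Processes, Cambridge University Press, 2006.

\bibitem{Bo88} A. V. Bobylev, The theory of the nonlinear spatially uniform Boltzmann equation for Maxwell molecules, Soviet Sci. Rev. Sect. C Math. Phys. Rev. 7 (1988), 111--233.

\bibitem{BC02a} A. V. Bobylev and C. Cercignani, Exact eternal solutions of the Boltzmann equation, J. Stat. Phys. 106 (2002), 1019--1038.

\bibitem{BC02b} A. V. Bobylev and C. Cercignani, Self-similar solutions of the Boltzmann equation and their applications, J. Stat. Phys. 106 (2002), 1039--1071.

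\bibitem{BCG09} A. V. Bobylev, C. Cercignani and I. M. Gamba, On the self-similar asymptotics for generalized nonlinear kinetic Maxwell models, Comm. Math. Phys. 291 (2009), 599--644.

\bibitem{Ca98} H. Cabannes, Proof of the conjecture on ``eternal'' positive solutions for a semi-continuous model of the Boltzmann equation, C. R. Acad. Sci. Paris S\'er. I Math. 327 (1998), 217--222.

\bibitem{CK10} M. Cannone and G. Karch, Infinite energy solutions to the homogeneous Boltzmann equation, Comm. Pure Appl. Math. 63 (2010), 747--778.

\bibitem{CL03} E. A. Carlen and X. Lu, Fast and slow convergence to equilibrium for Maxwellian molecules via Wild sums, J. Stat. Phys. 112 (2003), 59--134.

\bibitem{ChDe60} G. Choquet and J. Deny, Sur l'\'equation de convolution $\mu=\mu\ast\sigma$, C. R. Acad. Sci. Paris 250 (1960), 799--801.

\bibitem{De60} J. Deny, Sur l'\'equation de convolution $\mu=\mu\ast\sigma$, S\'eminaire Brelot-Choquet-Deny (Th\'eorie du potentiel) 4 (1959--1960), expos\'e 5.

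\bibitem{DuLi83} R. Durrett and T. M. Liggett, Fixed points of the smoothing transformation, Z. Wahrsch. Verw. Gebiete 64 (1983), 275--301.

\bibitem{GWZ26} H. Guo, K. Wang and M. Zhou, The Hamel-Nadirashvili conjecture for the Fisher-KPP equation, arXiv:2610.27896.

\bibitem{HaNa01} F. Hamel and N. Nadirashvili, Travelling fronts and entire solutions of the Fisher-KPP equation in $\R^N$, Arch. Ration. Mech. Anal. 157 (2001), 91--163.

\bibitem{LiZl16} T. S. Lim and A. Zlato\v{s}, Transition fronts for inhomogeneous Fisher-KPP reactions and non-local diffusion, Trans. Amer. Math. Soc. 368 (2016), 8615--8631.

\bibitem{MePe08} G. Menon and R. L. Pego, The scaling attractor and ultimate dynamics for Smoluchowski's coagulation equations, J. Nonlinear Sci. 18 (2008), 143--190.

\bibitem{Mo12} Y. Morimoto, A remark on Cannone-Karch solutions to the homogeneous Boltzmann equation for Maxwellian molecules, Kinet. Relat. Models 5 (2012), 551--561.

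\bibitem{MYZ17} Y. Morimoto, T. Yang and H. Zhao, Convergence to self-similar solutions for the homogeneous Boltzmann equation, J. Eur. Math. Soc. 19 (2017), 2241--2267.

\bibitem{ShSh16} W. Shen and Z. Shen, Transition fronts in nonlocal Fisher-KPP equations in time heterogeneous media, Commun. Pure Appl. Anal. 15 (2016), 1193--1213.

\bibitem{ToVi99} G. Toscani and C. Villani, Probability metrics and uniqueness of the solution to the Boltzmann equation for a Maxwell gas, J. Stat. Phys. 94 (1999), 619--637.

\bibitem{Vi02} C. Villani, A review of mathematical topics in collisional kinetic theory, Handbook of Mathematical Fluid Dynamics, Vol. I, North-Holland, 2002, 71--305.

\bibitem{Zl12} A. Zlato\v{s}, Transition fronts in inhomogeneous Fisher-KPP reaction-diffusion equations, J. Math. Pures Appl. 98 (2012), 89--102.

\end{thebibliography}

\end{document}
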